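\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
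\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}

\title[Hodge structures of Siegel modular threefolds]
{An isomorphism of Hodge structures between Siegel modular threefolds
for the split and the non-split symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Eichler--Jacquet--Langlands correspondence between Siegel cusp forms
for the arithmetic groups $\Gamma(D_1,D_2)$ in the non-split $\bQ$-forms of $Sp(2;\bR)$
and paramodular newforms is induced by an isomorphism of rational Hodge structures.
The result covers all eigenforms of general type and of weight
$\det^k\otimes\mathrm{Sym}_j$ with $k\geq 4$. It extends to arbitrary level under a local
condition on root numbers. It is an analogue in degree two of Ribet's isogeny between
Jacobians of Shimura curves and modular curves, and of the Hodge classes of Ichino and
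Prasanna.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a quaternion division algebra $B$ over $\bQ$ which splits at the real place, and a
factorization $D=D_1D_2$ of its discriminant. As in Kitayama \cite{Kit}, let
$\Gamma(D_1,D_2)$ be the stabilizer, in the quaternion unitary group $U(2;B)$, of a maximal
lattice which is principal at the primes dividing $D_1$ and non-principal at the primes
dividing $D_2$. It is a lattice in $Sp(2;\bR)$, and it is not commensurable with any
paramodular group $K(N)$.

For a group $\Gamma$ of either kind, the space $S_{k,j}(\Gamma)$ of cusp forms of weight
$\det^k\otimes\mathrm{Sym}_j$, with $k\geq3$ and $j$ even, contributes to the cohomology
$H^3(\Gamma\backslash\fH_2,\cV_{k,j})$ of a rational local system $\cV_{k,j}$. A Hecke
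eigenform is of \emph{general type} if its spinor $L$-function is that of a cuspidal
representation of $GL(4)$. This excludes only lifts, such as those of Saito--Kurokawa and
Yoshida. The eigenforms of general type cut out a pure rational Hodge structure
$H^3(\Gamma\backslash\fH_2,\cV_{k,j})_{\mathrm{gt}}$. Our main theorem
(Theorem \ref{thm:main}) compares these Hodge structures for the split and the non-split
groups. For example, for $k\geq4$ it gives a Hecke equivariant isomorphism of rational
Hodge structures
\begin{equation}\label{eq:intro}
H^3\big(\Gamma(1,D)\backslash\fH_2,\cV_{k,j}\big)_{\mathrm{gt}}\ \simeq\
H^3\big(K(D)\backslash\fH_2,\cV_{k,j}\big)_{\mathrm{gt}}^{\mathrm{new}}.
\end{equation}
Thus the correspondence of eigenforms is induced by a Hodge class on the product of the
two threefolds. The statement for all $\Gamma(D_1,D_2)$ is Corollary \ref{cor:main}.

Correspondences between the $\bQ$-forms of $Sp(2)$ were first approached through dimension
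formulae, by Ibukiyama and Hashimoto \cite{Ibu},\cite{HI} when $B$ is definite. For
indefinite $B$, dimension formulae were found by Hashimoto \cite{Has}, Wakatsuki \cite{Wak}
and Kitayama \cite{Kit}, and such a correspondence is the first motivation given in
\cite{Kit}. For Hecke eigenvalues it is now known, by R\"osner and Weissauer \cite{RW} and
by Arthur \cite{Art} and Ishimoto \cite{Ish}. Geometric realizations of Jacquet--Langlands
correspondences have been constructed in characteristic $p$ and $p$-adically
(cf. \cite{XZ},\cite{vH},\cite{vHS}), but they do not compare periods. The mixed Hodge
structures of the non-split threefolds were studied by Oda and Schwermer \cite{OS}.

In degree one and weight two, the analogue of \eqref{eq:intro} is Ribet's isogeny
\cite{Rib} between the Jacobian of a Shimura curve and the new part of $J_0(D)$. Its proof
depends on the Tate conjecture for homomorphisms of abelian varieties. Ichino and Prasanna
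\cite{IP} constructed Hodge classes for inner forms of $GL(2)$ over totally real fields,
and Sweeting \cite{Swe} constructed Hodge classes attached to Yoshida lifts. As far as we
know, no case of general type in degree two was known. The Tate conjecture predicts
\eqref{eq:intro}, but it is not available here. Relations among critical $L$-values are
not enough either. The Hodge structure of an eigenform has rank four, and Petersson norms
and Deligne's periods give only some quadratic expressions in its period matrix.

We describe the proof. The model is Shintani's lifting \cite{Shn}, whose Fourier
coefficients are periods over geodesics, combined with Waldspurger's variation of the
additive character \cite{Wal}. In degree one, Shimura \cite{Shi} and Prasanna \cite{Pra}
studied periods on Shimura curves in this way. We regard our two groups as orthogonal
groups of signature $(3,2)$ and proceed in three steps.

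\vspace{1mm}
(i) We find quadratic twists of the two representations which have the same non-zero theta
lift to the metaplectic group of degree two. This needs non-vanishing central values, which
we obtain from Fourier--Jacobi coefficients and multiplicity one for $SL(2)$.

(ii) The Levi subgroup of the Siegel parabolic subgroup defines $3$-cycles whose periods
are values of Koecher--Maass series. We prove that for $k\geq4$ these cycles detect one
half of the cohomology, including its non-holomorphic part.

(iii) These periods can be read off from the common theta lift. Hence the theta
correspondence respects the rational structures on that half. The Rallis inner product
formula gives the same conclusion on the other half.

\vspace{1mm}
Section \ref{sec:pre} fixes notation and states the results which we quote. Among them is
Arthur's classification, which we use as published. Section \ref{sec:main} contains the
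main theorem. The three steps occupy sections \ref{sec:generic}, \ref{sec:cycles} and
\ref{sec:compare}. In section \ref{sec:example} we deduce \eqref{eq:intro} and give a
numerical example.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:pre}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $[G]=G(\bQ)\backslash G(\bA)$. We fix a non-trivial character $\psi$ of $\bA/\bQ$
and put $\psi_m(x)=\psi(mx)$. The quadratic character attached to $\sqrt a$ is $\chi_a$,
both locally and globally. It is also regarded as a character of special orthogonal groups
through the spinor norm.

\subsection{The groups}\label{subsec:groups}

From now on $B$ is an indefinite quaternion algebra, possibly $M(2;\bQ)$, and $G_B$ is the
adjoint group of $U(2;B)$. For $a\in\bQ^\times$ let $V_0$ be the space of pure quaternions
with the quadratic form $Q(x)=-a\,x\overline{x}$, and put
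\[ V_B(a)=\bQ e_+\oplus V_0\oplus\bQ e_-,\qquad Q(e_\pm)=0,\quad (e_+,e_-)=1, \]
where $(x,x)=2Q(x)$ and $e_\pm\perp V_0$. For split $B$ we write $V(a)$. The space $V_B(a)$
is isometric to $V_B(1)$ scaled by $a$, and $SO(V_B(a))=G_B$.

Let $V=V_B(a)$ with $a>0$, and put $G=SO(V)$ and $H=SO(V_0)$. For $y>0$ let
$\bt(y)\in G(\bR)$ act by $y^{\pm1}$ on $e_\pm$ and trivially on $V_0$. The unipotent radical
of the stabilizer of $\bQ e_+$ is $N=\{\bn(X)\mid X\in V_0\}$, and conjugation by $h\bt(y)$
sends $\bn(X)$ to $\bn(yhX)$. For a cusp form $f$ and $\xi\in V_0$ we put
\[ f_\xi(g)=\int_{[N]}f(\bn(X)g)\,\psi(-(\xi,X))\,dX,\qquad
\cB_\xi(f)=\int_{[H_\xi]}f_\xi(h)\,dh, \]
where $H_\xi$ is the stabilizer of $\xi$. The special Bessel period $\cB_\xi$ will be used
only when $B$ is a division algebra and $\xi\neq0$.

Take an orthogonal basis $e_1,\dots,e_5$ of $V_\bR$ with $(e_l,e_l)=1,1,1,-1,-1$ and
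$e_\pm=(e_3\pm e_5)/\sqrt2$. By means of these bases we identify the spaces $V_\bR$ for all
$B$ and all $a>0$, and we use the same Haar measures on the real groups for all of them.
Haar measures on finite adelic groups give rational volumes to compact open subgroups. Put
\[ K_\infty=SO(3)\times SO(2),\qquad \delta=\diag(1,-1,1,-1,1)\in H(\bR). \]
The element $\delta$ normalizes $K_\infty$ and lies outside $G(\bR)^0$. We identify the
complex Lie algebra of $G$ with $\wedge^2V_\bC$. Its non-compact part is
$\fp=\fp^+\oplus\fp^-$, where $\fp^\pm$ has the basis
$X_l^\pm=e_l\wedge(e_4\pm\sqrt{-1}e_5)$, $l=1,2,3$.

\subsection{Representations of general type}\label{subsec:gt}

Let $k\geq3$ and let $j\geq 0$ be even. Let $\cV=\cV_{k,j}$ be the Cartan component of
$V^{\otimes(k-3)}\otimes(\wedge^2V)^{\otimes j/2}$, with the induced bilinear form. The group
$G(\bR)$ has two discrete series representations with the infinitesimal character of $\cV$.
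One of them, $\pi^0_\infty$, is generated by holomorphic forms of weight
$\det^k\otimes\mathrm{Sym}_j$ and is not generic. The other, $\pi^1_\infty$, is generic.

An irreducible representation $\pi$ of $G(\bA_f)$ is \emph{of general type and weight
$(k,j)$} if $\pi^0_\infty\otimes\pi$ is cuspidal automorphic and has almost everywhere the
Satake parameters of a cuspidal representation $\Pi$ of $GL(4;\bA)$. Then $\Pi$ is
cohomological and symplectic, and it is tempered \cite{Car}. Let $\phi_p$ be the
$L$-parameter of $\Pi_p$. Its component group is the free $\bZ/2\bZ$-module on the distinct
irreducible symplectic summands of $\phi_p$. Let $\mathbf z$ be the image of
$-1\in Sp(2;\bC)$ in this group. The members $\pi(\phi_p,\eta)$ of the local packet are
indexed by the characters $\eta$ of the component group. The member $\pi(\phi_p,\eta)$
belongs to the split group exactly when $\eta(\mathbf z)=1$, and it is generic exactly when
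$\eta=1$.

By \cite{Art} and \cite{Ish}, the part of the discrete spectrum of $G$ attached to $\Pi$ is
cuspidal and is the multiplicity free sum of all
$\pi^i_\infty\otimes\bigotimes_p\pi(\phi_p,\eta_p)$, where $i=0,1$ and
$\eta_p(\mathbf z)=-1$ exactly for $p\mid D$. In particular
\[ \pi^*=\textstyle\bigotimes_p\pi(\phi_p,1) \]
is a representation of general type of the split group. We call it the \emph{generic
transfer} of $\pi$.

For $a\in\bQ_p^\times$ we define a character $\eta^{(a)}$ of the component group by its values
on the symplectic summands $\phi'$ of $\phi_p$:
\[ \eta^{(a)}(\phi')=\epsilon(\tfrac12,\phi')\,\epsilon(\tfrac12,\phi'\otimes\chi_a)\,
\chi_a(-1)^{\dim\phi'/2}. \]

\subsection{Hodge structures}\label{subsec:hodge}

Put $X_K=G(\bQ)\backslash G(\bA)/K_\infty K$ and
$\mathcal H=\varinjlim_K H^3_c(X_K,\cV)$, where $\cV$ is regarded as a variation of rational
Hodge structure of weight $0$. Let $\pi$ be of general type. Let $E\subset\bC$ be a number
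field over which $\pi$ and its local components have models, and write $\pi_E$ for the model
of $\pi$. We define
\[ M(\pi)=\Hom_{E[G(\bA_f)]}(\pi_E,\mathcal H\otimes_\bQ E). \]
For an embedding $\tau:E\to\bC$, a subscript $\tau$ means $\otimes_{E,\tau}\bC$. Thus
$M(\pi)\otimes_\bQ\bC=\bigoplus_\tau M(\pi)_\tau$.

The Hecke eigenvalues of $\pi_\tau$ are those of the conjugate ${}^\tau\Pi$, which is cuspidal
\cite{Clo}. They do not occur in the boundary cohomology, because eigenvalues induced from a
proper Levi subgroup belong to a non-cuspidal isobaric representation of $GL(4)$. So, for
these eigenvalues, compactly supported, ordinary and cuspidal cohomology agree. In particular
$\pi_\tau$ is of general type, and $M(\pi)$ is a polarizable rational Hodge structure of
weight $3$ with an action of $E$.

Its Hodge decomposition is as follows (cf. \cite{BW},\cite{Fal},\cite{HZ}). The restriction of
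$\pi^i_\infty$ to $G(\bR)^0$ is $\cD_i\oplus\delta\cD_i$ with $\cD_i$ irreducible. The space
$\Hom_{K_\infty}(\wedge^3\fp,\cD_i\otimes\cV)$ is a line, and we fix a generator $c_i$. Choose
embeddings $A_i$ of $\pi^i_\infty\otimes\pi_\tau$ in the space of cusp forms. For
$v\in\pi_\tau$, the composite of $c_i$ with $A_i(\,\cdot\otimes v)$ is a rapidly decreasing
closed $3$-form. By \cite{Bor} it defines a class $\omega_i(v)\in\mathcal H\otimes\bC$. Then
\begin{equation}\label{eq:basis}
\omega_0,\quad\omega_1,\quad\delta\omega_1,\quad\delta\omega_0
\end{equation}
is a basis of $M(\pi)_\tau$. These vectors have four distinct Hodge types, which depend only on
$(k,j)$.

Here $\delta$ acts by right translation. It is an $E$-linear involution of $M(\pi)$, with
eigenspaces $M(\pi)^\pm$ of dimension two. Fix a non-zero invariant bilinear form $(\ ,\ )$ on
the self-dual representation $\pi_E$. The cup product on $X_K$, multiplied by
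$\mathrm{vol}(K)$, defines a non-degenerate $E$-bilinear form on $M(\pi)$ by
\[ x_1(v_1)\cup x_2(v_2)=\langle x_1,x_2\rangle\,(v_1,v_2). \]
Since $\delta$ reverses the orientation, $M(\pi)^+$ and $M(\pi)^-$ are isotropic and dual to
each other. Fix also invariant bilinear forms on $\pi^i_\infty$, and define
$\Omega_i\in\bC^\times$ by
\begin{equation}\label{eq:pet}
\int_{[G]}A_i(w_1\otimes v_1)\,A_i(w_2\otimes v_2)\,dg=\Omega_i\,(w_1,w_2)(v_1,v_2).
\end{equation}
Up to order, the only non-zero pairings of the vectors \eqref{eq:basis} are
\begin{equation}\label{eq:cup}
\langle\omega_i,\delta\omega_i\rangle=\gamma_i\,\Omega_i\qquad(i=0,1),
\end{equation}
where $\gamma_i$ depends only on the choices made at the real place.

If $a>0$, then $\chi_a$ is a locally constant function on $X_K$ for small $K$, with values
$\pm1$. Multiplication by it gives an isomorphism of Hodge structures
\begin{equation}\label{eq:twist}
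M(\pi)\simeq M(\pi\otimes\chi_a).
\end{equation}

\subsection{The theta correspondence}\label{subsec:theta}

Let $\Mp$ be the metaplectic cover of the split group $Sp(2)$, which acts on a space with
symplectic basis $\mathsf e_1,\mathsf e_2,\mathsf f_1,\mathsf f_2$. The unipotent radical of the
stabilizer of $\langle\mathsf e_1,\mathsf e_2\rangle$ consists of elements $\bn(\beta)$, with
$\beta$ symmetric of size two. We write $F_T$ for the Fourier coefficient of an automorphic form
$F$ with respect to $\psi(\tr\,T\beta)$. A local or global representation of $\Mp$ is
\emph{$d$-generic} if it has a non-zero Whittaker functional, or Whittaker coefficient, for a
generic character which extends the character given by $T=\diag(0,d)$.

The Weil representation of $\Mp\times SO(V)$ acts on the Schwartz space $\cS(V^2)$. The group
$SO(V)$ acts linearly, and $\bn(\beta)$ acts by $\psi(\tr\,\beta Q(x))$, where
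$Q(x)=\frac12((x_l,x_m))_{l,m}$. We put
\[ \theta(\varphi,f)(g')=\int_{[G]}\sum_{x\in V^2}(g'\varphi)(g^{-1}x)\,f(g)\,dg , \]
and we write $\overline\theta$ for the same construction with $\overline\psi$. Let $\Pi$ and
$\phi_p$ be as in subsection \ref{subsec:gt}. We quote the following results.

\vspace{2mm}\noindent
(T1) (\cite[Theorems 8.1, 12.1 and Corollary 9.3]{GS}, \cite{GT2}.)
Let $\sigma(\phi_p,\eta)$ be the theta lift of $\pi(\phi_p,\eta)$ from the local space
$V_B(1)$ to which it belongs. For $a\in\bQ_p^\times$, the space of $G_B(\bQ_p)$-coinvariants of
$\cS(V_B(a)^2)\otimes\pi(\phi_p,\eta)\otimes\chi_a$ is irreducible and isomorphic to
$\sigma(\phi_p,\eta\eta^{(a)})$. The representation $\sigma(\phi_p,\eta)$ is tempered, and it is
$d$-generic if and only if $\eta=\eta^{(d)}$. For almost all $p$ it is a direct summand of a
unitary principal series.

\vspace{1mm}\noindent
(T2) (\cite{Li},\cite{AB}.)
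The theta lifts $\sigma^0_\infty,\sigma^1_\infty$ of $\pi^0_\infty,\pi^1_\infty$ from signature
$(3,2)$ are discrete series which are neither holomorphic nor antiholomorphic. From signature
$(2,3)$, the lifts of $\pi^0_\infty,\pi^1_\infty$ are $\sigma^1_\infty,\sigma^0_\infty$
respectively.

\vspace{1mm}\noindent
(T3) (\cite{GI},\cite{Ish}.)
The representation $\sigma^i_\infty\otimes\bigotimes_p\sigma(\phi_p,\eta_p)$ occurs in the
discrete spectrum of $\Mp$ if and only if $\prod_p\eta_p(\mathbf z)=\epsilon(\frac12,\Pi)$. It is
then cuspidal and has multiplicity one.

\vspace{1mm}\noindent
(T4) (Rallis inner product formula; \cite{GT1}, \cite[section 2]{FM}, \cite{Yam}.)
Let $f_1,f_2$ belong to $\pi^i_\infty\otimes\pi$. Let $S$ be a finite set of places, containing
$\infty$, outside which all data are unramified and the hyperspecial subgroups have volume one.
Then
\[ \int_{[Sp(2)]}\theta(\varphi_1,f_1)\,\overline\theta(\varphi_2,f_2)
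=\frac{\kappa\,L^S(\frac12,\Pi)}{\zeta^S(2)\zeta^S(4)}
\int_{G(\bQ_S)}(g\varphi_1,\varphi_2)\,(gf_1,f_2)\,dg . \]
Here $(\varphi_1,\varphi_2)=\int\varphi_1\varphi_2$ for the self-dual measure,
$(f_1,f_2)=\int_{[G]}f_1f_2$, and $\kappa\neq0$ does not depend on $V$. The last integral
converges absolutely. The theta lift of $\pi^i_\infty\otimes\pi$ is non-zero if and only if
$L(\frac12,\Pi)\neq0$. It is then irreducible and cuspidal, and its local components are the
local lifts.

\vspace{1mm}\noindent
(T5) (\cite{Fur}; see also \cite[section 2]{FM}.)
If a cuspidal representation of $\Mp$ is $d$-generic, then its theta lift to $SO(V(d))$ is
non-zero and globally generic. If $B$ is a division algebra and the theta lift of a cuspidal
representation of $SO(V_B(a))$ is $d$-generic, then $\cB_\xi$ is non-zero on that representation
for some $\xi\in V_0$ with $Q(\xi)=d$.

\vspace{1mm}\noindent
(T6) (\cite[Theorem 7.1.2]{GR}.)
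There are non-zero constants $\Omega({}^\gamma\Pi)$ such that
\[ \gamma\bigg(\frac{L^S(\frac12,\Pi\otimes\chi_a)}{\Omega(\Pi)}\bigg)
=\frac{L^S(\frac12,{}^\gamma\Pi\otimes\chi_a)}{\Omega({}^\gamma\Pi)} \]
for all $\gamma\in\Aut(\bC)$, all rational $a>0$ and all finite $S\ni\infty$. (The square of the
Gauss sum of $\chi_a$, which occurs in \cite{GR}, is rational. The finite Euler factors at
$\frac12$ are compatible with $\gamma$.)

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main result}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a local component $\pi(\phi_p,\eta_p)$ we consider the condition
\begin{equation}\tag{$*$}
\eta_p=\eta^{(a_p)}\eta^{(b_p)}\quad\text{for some }a_p,b_p\in\bQ_p^\times .
\end{equation}

\begin{theorem}\label{thm:main}
Let $B$ be an indefinite quaternion division algebra over $\bQ$. Let $\pi^B$ be a
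representation of $G_B(\bA_f)$ of general type and weight $(k,j)$, with $k\geq4$, and let
$\pi^*$ be its generic transfer to the split group. Suppose that every $\pi^B_p$ satisfies
$(*)$. This is the case if every $\pi_p^B$ is generic or has a non-zero Iwahori fixed vector.
Then, for any number field $E$ as in subsection \ref{subsec:hodge} for both representations,
there is an $E$-linear isomorphism of rational Hodge structures
\[ M(\pi^*)\ \simeq\ M(\pi^B). \]
\end{theorem}

For an eigenform $F\in S_{k,j}(\Gamma)$ of the Hecke operators prime to $D$, let
$H^3(\Gamma\backslash\fH_2,\cV_{k,j})_F$ be the rational subspace belonging to the Galois
conjugates of the eigenvalues of $F$.

\begin{corollary}\label{cor:main}
Let $k\geq4$, and let $F\in S_{k,j}(\Gamma(D_1,D_2))$ be an eigenform of general type whose
eigenspace has dimension $r$. Let $F^*\in S_{k,j}(K(N))$ be the paramodular newform with the
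same eigenvalues. Then there is a Hecke equivariant isomorphism of rational Hodge structures
\[ H^3\big(\Gamma(D_1,D_2)\backslash\fH_2,\cV_{k,j}\big)_F\ \simeq\
H^3\big(K(N)\backslash\fH_2,\cV_{k,j}\big)_{F^*}^{\oplus r}. \]
\end{corollary}

The proof of the theorem occupies sections \ref{sec:generic}--\ref{sec:compare}. Here we verify
the assertion about $(*)$ and deduce the corollary.

\begin{lemma}\label{lem:star}
Condition $(*)$ holds if $\pi(\phi_p,\eta_p)$ is generic or has a non-zero Iwahori fixed vector.
\end{lemma}
\begin{proof}
In the generic case take $a_p=b_p=1$. In the other case the representation is a subquotient of
an unramified principal series, so $\phi_p$ restricts to a sum of characters of the Weil group.
Its symplectic summands are therefore of the form $\chi_c\otimes S_{2n}$, where $S_{2n}$ is the
irreducible representation of $SL(2;\bC)$ of dimension $2n$. The sign
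$\epsilon(\frac12,\chi_c\otimes S_{2n})\chi_c(-1)^n$ is $-1$ if $c$ is a square, and $+1$
otherwise. Hence $\eta^{(a)}\eta^{(b)}$ takes the value $-1$ on $\chi_c\otimes S_{2n}$ if and only
if exactly one of $a,b$ lies in the square class of $c$. There are at most two distinct
symplectic summands, and if there are two, their classes $c$ differ. Since $\bQ_p^\times$ has at
least four square classes, every character is obtained.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By strong approximation, $\Gamma(D_1,D_2)\backslash\fH_2=X_K$, where $K$ is the image of the
group of adelic similitudes which stabilize the lattice. Each $K_p$ contains an Iwahori subgroup.
Let $E_0$ be the Hecke field of $F$, and take $E\supset E_0$ large. After $\otimes_{E_0}E$, the
left side becomes $\bigoplus M(\pi^B)\otimes_E(\pi_E^B)^K$, where $\pi^B$ runs over the
representations with the eigenvalues of $F$ and with $K$-fixed vectors. We have
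$\sum\dim(\pi^B)^K=r$.

Among the members of a tempered packet of the split group, only the generic one has paramodular
vectors, and at the conductor $N$ these form a line \cite[section 7.5]{RS}. So the right side
becomes $M(\pi^*)^{\oplus r}$. By Theorem \ref{thm:main}, the sums of $[E:E_0]$ copies of the two
sides are isomorphic. Polarizable Hodge structures with an action of $E_0$ form a semisimple
category, so the two sides are isomorphic.
\end{proof}

\begin{remark}
The hypothesis $k\geq4$ enters only through Lemma \ref{lem:limit}. We do not treat $k=3$, nor
local components which violate $(*)$. We also do not prove that the Hodge classes are algebraic,
or that their $\ell$-adic realizations are Galois invariant.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The generic cusp forms on the metaplectic group}\label{sec:generic}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

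In this section we find the quadratic twists. We need the following auxiliary result.

\begin{proposition}\label{prop:generic}
Let $\sigma$ be a cuspidal representation as in \textup{(T3)}. If every $\sigma_p$ is
$d_p$-generic for some $d_p\in\bQ_p^\times$, then $\sigma$ is $d$-generic for some
$d\in\bQ^\times$.
\end{proposition}

Let $U_{11},U_{12},U_{22}$ be the root subgroups given by the entries of $\beta$. The stabilizer
of $\mathsf e_1$ is the Jacobi group $\cJ=SL(2)\ltimes U$. Here $U$ is a Heisenberg group with
center $U_{11}$, and $SL(2)$ acts on $\langle\mathsf e_2,\mathsf f_2\rangle$ and contains
$U_{22}$. For $m\neq0$ let $\mathcal W_m$ be the Weil representation of the cover of $\cJ$ with
central character $\psi_m$. It acts on Schwartz functions of one variable $x$, and $\bn(\beta)$
acts by
\begin{equation}\label{eq:schr}
\psi\big(m(\beta_{11}+2\beta_{12}x+\beta_{22}x^2)\big).
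\end{equation}

\subsection{Two local lemmas}

\begin{lemma}\label{lem:spectrum}
Let $\sigma$ be as in Proposition \ref{prop:generic} and let $v$ be any place. There is a test
function $\alpha_v$, supported on the open set of non-degenerate $T$ which are isotropic over
$\bQ_v$, such that $\int\widehat\alpha_v(\beta)\sigma_v(\bn(\beta))\,d\beta\neq0$.
\end{lemma}
\begin{proof}
Let $v$ be finite. A Whittaker functional transforms under $U/U_{11}$ by a non-trivial character,
and $SL(2;\bQ_v)$ permutes these characters transitively. So some twisted Jacquet module of
$\sigma_v$ along $U_{11}U_{12}$, for a character trivial on $U_{11}$ and non-trivial on $U_{12}$,
is non-zero. As a non-zero smooth $U_{22}$-module it has a character as a quotient. Thus
$\sigma_v$ has a non-zero functional for some $T$ with $T_{11}=0$ and $T_{12}\neq0$. Take
$\alpha_v(T)\neq0$.

Let $v=\infty$, and suppose that the spectral measure of the $\bn(\beta)$ is supported on
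$\det T\geq0$. For a non-zero vector $u$, let $\mathsf A_u$ be the self-adjoint generator of the
group of transvections along $u$. Its kernel is zero, since the matrix coefficients of
$\sigma_\infty$ vanish at infinity. As $T_{11}T_{22}\geq0$ on the spectrum, conjugation shows that
$\mathrm{sgn}\,\mathsf A_u=\mathrm{sgn}\,\mathsf A_{u'}$ whenever $u,u'$ span a Lagrangian plane.
Any two non-zero vectors are related in this way to a third. So $\mathrm{sgn}\,\mathsf A_u$ is
independent of $u$. It therefore commutes with the group and is a scalar. Then
$\sum_l(\mathsf A_{\mathsf e_l}+\mathsf A_{\mathsf f_l})$, which generates the center of the
maximal compact subgroup, is semibounded. This forces $\sigma_\infty$ to be holomorphic or
antiholomorphic, contrary to (T2).
\end{proof}

\begin{lemma}\label{lem:unram}
Let $\sigma_p$ be a direct summand of a unitary principal series, and let $\rho$ be an irreducible
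unitary representation of $SL(2;\bQ_p)$. If there is a non-zero $\cJ$-invariant pairing between
$\sigma_p$ and $\overline\rho\otimes\overline{\mathcal W}_m$, then $\rho$ is $\psi_{-m}$-generic.
\end{lemma}
\begin{proof}
We may replace $\sigma_p$ by a representation induced from the Siegel parabolic subgroup, starting
from a unitary principal series $\mu$ of $GL(2)$ twisted by the Weil index. The group $\cJ$ has two
orbits of Lagrangian planes. Over the planes which contain $\mathsf e_1$, the group $U_{11}$ acts
trivially, so they do not contribute.

The open orbit contains $\langle\mathsf e_2,\mathsf f_1\rangle$. Its stabilizer is
$R=\{\diag(t,t^{-1})\}U_{12}U_{22}$, with modulus character $|t|^3$. It acts on this plane through
the mirabolic subgroup of $GL(2)$, with kernel $U_{22}$. The open orbit thus gives the unnormalized
compact induction from $R$ of $\mu\otimes|t|^{3/2}$, up to a unitary genuine character. By the
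Kirillov model, the restriction of $\mu$ to the mirabolic subgroup has one constituent compactly
induced from a non-trivial character of $U_{12}$, and two characters of absolute value $|t|^{1/2}$.
The pairing is non-zero on the representation induced from one of these three. We apply Frobenius
reciprocity.

In the first case we get a functional on $\overline\rho\otimes\overline{\mathcal W}_m$ which is
invariant under $U_{22}$ and transforms non-trivially under $U_{12}$. By \eqref{eq:schr} it factors
through evaluation at a point $x\neq0$. So $\overline\rho$ is $\psi_{mx^2}$-generic, and $\rho$ is
$\psi_{-m}$-generic.

In the other cases we get a functional which is invariant under $U_{12}U_{22}$ and transforms under
the torus by a character of absolute value $|t|^{3-2}$. It factors through evaluation at $x=0$,
which transforms by a character of absolute value $|t|^{1/2}$. Hence $\overline\rho$ embeds in a
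normalized principal series whose inducing character has absolute value $|t|^{-1/2}$. Such a
principal series is irreducible, so $\rho$ is generic for every non-trivial character.
\end{proof}

\subsection{Proof of Proposition \ref{prop:generic}}

Suppose that $\sigma$ is not $d$-generic for any $d$. For a smooth vector $F\in\sigma$, expand its
constant term along $U_{11}$ in characters of $U/U_{11}$. The trivial character contributes zero by
cuspidality. The others are conjugate under $SL(2;\bQ)$ to a character trivial on $U_{12}$. When we
expand the coefficient of this character along $U_{22}$, we obtain Whittaker coefficients and a term
which factors through the Siegel constant term. All of these vanish. So $F_T=0$ when $T_{11}=0$, and
by conjugation
\begin{equation}\label{eq:iso}
F_T=0\quad\text{for all $F\in\sigma$ and all $T$ which are isotropic over $\bQ$.}
\end{equation}
This includes the degenerate $T$.

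Choose a finite set $S\ni\infty$ outside which Lemma \ref{lem:unram} applies. Apply the operators of
Lemma \ref{lem:spectrum}, for $v\in S$, to a suitable $F$ to obtain $F'\neq0$. By weak approximation
$F'(g)\neq0$ for some $g$ with trivial components in $S$. We have
$F'_T(g)=\prod_{v\in S}\alpha_v(T)\cdot F_T(g)$. So $\sigma$ has a non-zero coefficient at a
non-degenerate $T$ which is isotropic at all places in $S$. We may take $T=\diag(m,n)$, and then
$-n/m$ is a square in $\bQ_v$ for all $v\in S$.

For $\varphi\in\mathcal W_m$ with theta series $\vartheta_\varphi$, consider the function
\[ \mathrm{FJ}(F,\varphi)(g)=\int_{[U]}F(ug)\,\overline{\vartheta_\varphi(ug)}\,du \]
on $[SL(2)]$. By unfolding $\vartheta_\varphi$, its $\psi_{n'}$-coefficient at $1$ is
\[ \int_\bA F_{\diag(m,n')}(u(x))\,\overline{\varphi(x)}\,dx , \]
where $u(x)$ runs over the root subgroup of $U$ complementary to $U_{11}U_{12}$. By \eqref{eq:iso}
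this vanishes identically for $n'=0$ and for $n'=-m$. It does not vanish identically for $n'=n$.

So the functions $\mathrm{FJ}(F,\varphi)$ span a space whose closure is a sum of irreducible cuspidal
representations. After convolution with a test function, Fourier coefficients are continuous on
$L^2$. Hence one summand $\rho$ has a non-zero $\psi_n$-coefficient, and its $\psi_{-m}$-coefficient
is zero.

Every $\rho_v$ is $\psi_{-m}$-generic. For $v\in S$ this holds because $-n/m$ is a square, and for
$v\notin S$ it is Lemma \ref{lem:unram}. Let $\rho'$ be the conjugate of $\rho$ by
$\diag(-m/n,1)\in GL(2;\bQ)$, so that $\rho'$ has a non-zero $\psi_{-m}$-coefficient. At each place,
$\rho_v$ and $\rho'_v$ are $\psi_{-m}$-generic constituents of the restriction of one irreducible
representation of $GL(2)$. They are isomorphic by uniqueness of Whittaker models. Multiplicity one for
$SL(2)$ \cite{Ram} gives $\rho=\rho'$, which is a contradiction. \qed

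\subsection{The choice of twists}

\begin{proposition}\label{prop:twists}
$(1)$ If a cuspidal representation $\sigma^1_\infty\otimes\bigotimes_p\sigma(\phi_p,\eta_p)$ is
$d$-generic, then $d>0$ and $L(\frac12,\Pi\otimes\chi_d)\neq0$. \\
$(2)$ Let $\pi^B=\bigotimes_p\pi(\phi_p,\eta_p)$ be as in Theorem \ref{thm:main}. There are positive
rational numbers $a,b$ such that $\eta_p=\eta^{(a)}\eta^{(b)}$ for all $p$ and
\[ L(\tfrac12,\Pi\otimes\chi_a)\,L(\tfrac12,\Pi\otimes\chi_b)\neq0 . \]
\end{proposition}
\begin{proof}
(1) By (T5), the lift to $SO(V(d))$ is non-zero and generic. It is cuspidal, because a non-zero lift
to a smaller space of the Witt tower would make the unramified components non-tempered. If $d<0$, its
real component would be $\pi^0_\infty$ by (T2), and this is not generic. So $d>0$. The lift is
attached to $\Pi\otimes\chi_d$, and its theta lift back to $\Mp$ is non-zero by adjointness. Now apply
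(T4).

(2) Choose $a_p,b_p$ as in $(*)$, equal to $1$ for almost all $p$. Since $D$ has an even number of
prime factors,
\[ \textstyle\prod_p\eta^{(a_p)}(\mathbf z)=\prod_p\eta^{(b_p)}(\mathbf z). \]
Exchanging $a_p$ and $b_p$ at one prime $p\mid D$ changes the sign of both products. So we may assume
that they equal $\epsilon(\frac12,\Pi)$. By (T1), (T3) and Proposition \ref{prop:generic}, the
representation $\sigma^1_\infty\otimes\bigotimes_p\sigma(\phi_p,\eta^{(a_p)})$ is cuspidal and
$a$-generic for some $a\in\bQ^\times$. By (T1), $\eta^{(a)}=\eta^{(a_p)}$ at every $p$. We obtain $b$
in the same way, and we apply (1) to both.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The periods over Koecher--Maass cycles}\label{sec:cycles}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the notation of subsections \ref{subsec:groups}--\ref{subsec:hodge}. For neat $K$ put
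$K_H=K\cap H(\bA_f)$ and
\[ Y_K=\big(H(\bQ)\backslash H(\bA)/SO(2)K_H\big)\times\bR_{>0}, \]
where $SO(2)$ rotates $\langle e_1,e_2\rangle$. Let $\fh$ be the complex Lie algebra of
$H(\bR)\bt(\bR_{>0})$. Then $\fh\cap\fp$ has the basis
\[ e_1\wedge e_4,\qquad e_2\wedge e_4,\qquad e_3\wedge e_5 . \]
The exterior product $\mathbf x\in\wedge^3\fp$ of this basis orients $Y_K$, and
$\delta\mathbf x=-\mathbf x$. The map $(h,y)\mapsto h\bt(y)$ from $Y_K$ to $X_K$ is proper, and cusp
forms decrease rapidly along it. It is a generalized modular symbol in the sense of \cite{AsB}.

Let $\mathbf v\in\cV$ be the orthogonal projection of
$e_-^{\otimes(k-3)}\otimes(e_+\wedge e_-)^{\otimes j/2}$. It is rational and $H$-invariant, and
$\bt(y)^{-1}\mathbf v=y^{k-3}\mathbf v$. We obtain an $H(\bA_f)$-invariant linear form
\[ P:\mathcal H\longrightarrow\bQ,\qquad P(\omega)=\mathrm{vol}(K_H)\int_{Y_K}(\omega,\mathbf v), \]
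which satisfies $P(\delta\omega)=-P(\omega)$. By \cite{Bor} and Stokes' theorem, it can be computed
with rapidly decreasing forms. Hence, with the measure on $H(\bR)$ normalized by $\mathbf x$,
\begin{equation}\label{eq:PZ}
P(\omega_i(v))=Z\big(A_i(w_i^\circ\otimes v)\big),\qquad
Z(f)=\int_0^\infty\!\!\int_{[H]}f(h\bt(y))\,y^{k-3}\,dh\,\frac{dy}y ,
\end{equation}
where $w_i^\circ=(c_i(\mathbf x),\mathbf v)\in\cD_i$. For a holomorphic form, $Z(f)$ is a value of its
Koecher--Maass series. The aim of this section is the following.

\begin{proposition}\label{prop:inj}
Let $B$ be a division algebra and let $k\geq4$. Suppose that $\cB_{\xi_i}$ is non-zero on
$\pi^i_\infty\otimes\pi_\tau$ for $i=0,1$, where $Q(\xi_1)>0$. Then $x\mapsto P\circ x$ is injective
on $M(\pi)^-_\tau$.
\end{proposition}

\subsection{The real place}

\begin{lemma}\label{lem:arch}
Let $\ell$ be a linear form on the $K_\infty$-finite vectors of $\cD_i$ which transforms under $\fh$ by
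a character. If $\ell(w_i^\circ)=0$, then $\ell=0$.
\end{lemma}
\begin{proof}
Put $z_0=e_4+\sqrt{-1}e_5$. Let $z=z_1e_1+z_2e_2+z_3e_3$ be a non-zero isotropic vector, and let $z'$ be
a unit vector of $\langle e_1,e_2,e_3\rangle_\bC$ orthogonal to $z$. Put $(s,s')=(z_0,z)$ if $i=0$, and
$(s,s')=(z,z_0)$ if $i=1$. Let $\fu_i$ be the nilradical of the stabilizer of the flag
$\langle s\rangle\subset\langle s,s'\rangle$. Then
\[ \fu_0\cap\fp=\fp^+,\qquad \fu_1\cap\fp=\langle z\wedge e_4,\ z\wedge e_5,\ z'\wedge z_0\rangle . \]
We take $\cD_i$ to be the discrete series attached to $\fu_i$, and we write $\mathcal K_i$ for its
minimal $K_\infty$-type. We use two standard facts (cf. \cite[II.5]{BW}). First, the highest weight of
any $K_\infty$-type of $\cD_i$ is that of $\mathcal K_i$ plus a sum of weights of $\fu_i\cap\fp$.
Second, $c_i$, viewed as a map $\wedge^3\fp\otimes\cV\to\mathcal K_i$, is the projection onto the
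$K_\infty$-span of
\[ \wedge^3(\fu_i\cap\fp)\otimes s^{\otimes(k-3)}\otimes(s\wedge s')^{\otimes j/2}. \]

We first show that $w_i^\circ\neq0$. Since $\mathbf x\otimes\mathbf v$ is real, it is enough to show that
it pairs non-trivially with the last line. Take $z_3\neq0$. The pairing of $\mathbf x$ with
$\wedge^3(\fu_i\cap\fp)$ is non-zero for $i=0$. For $i=1$ it is a non-zero multiple of
$z_3(z_1z_2'-z_2z_1')=\pm\sqrt{-1}z_3^2$. The numbers $(e_-,s)$ and $(e_+\wedge e_-,s\wedge s')$ are also
non-zero. So $w_i^\circ\neq0$, and $w_i^\circ$ spans the line in $\mathcal K_i$ fixed by
$SO(2)\subset H(\bR)$. The form $\ell$ is invariant under this $SO(2)$. Hence $\ell(w_i^\circ)=0$ implies
that $\ell$ vanishes on $\mathcal K_i$.

Let $\mathcal F_n$ be the span of the $\fp^{m}\mathcal K_i$ with $m\leq n$. Assume that $\ell$ vanishes on
$\mathcal F_{n-1}$, where $n\geq1$. Then it vanishes on $\fh\mathcal F_{n-1}$. Since
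$\fp=(\fh\cap\fp)\oplus\fp^-$, it remains to prove that $\ell$ vanishes on $(\fp^-)^n\mathcal K_i$. For
$i=0$ this space is zero.

Let $i=1$. The weights of $\fu_1\cap\fp$ for $SO(3)\times SO(2)$ are $(1,1),(1,-1),(0,1)$, and
$\mathcal K_1$ has $SO(3)$-weight $\nu=k-1+j/2$. We realize the representation of $SO(3)$ of highest
weight $m$ as the homogeneous part $R_m$ of $\bC[t_1,t_2,t_3]/(t_1^2+t_2^2+t_3^2)$. By the first fact,
every $SO(3)$-type of $(\fp^-)^n\mathcal K_1$ has highest weight at least $\nu+n$. So there is an
$SO(3)$-equivariant map $\lambda:\bigoplus_{m\geq\nu}R_m\to\cD_1$ with
\[ \lambda(R_\nu)=\mathcal K_1,\qquad X_l^-\lambda(q)=\lambda(t_lq). \]
Also $\cD_1$ has no $SO(3)$-type of highest weight $\nu-1$, so $\sum_lX_l^+\lambda(t_lq)=0$ for
$q\in R_{\nu-1}$. Applying $(\fp^-)^{n-1}$, we get
\[ \textstyle\sum_lX_l^+\lambda(t_lq)\in\mathcal F_{n-1}\qquad(q\in R_{\nu+n-2}). \]
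Modulo $\fh$ we have $X_1^+\equiv-X_1^-$, $X_2^+\equiv-X_2^-$ and $X_3^+\equiv X_3^-$. Therefore
\[ 0=\ell\big(\lambda((-t_1^2-t_2^2+t_3^2)q)\big)=2\,\ell\big(\lambda(t_3^2q)\big). \]
In particular $\ell(\lambda(t_3^{\nu+n}))=0$. As $t_3^{\nu+n}$ spans the $SO(2)$-fixed line of
$R_{\nu+n}$, the form $\ell$ vanishes on $\lambda(R_{\nu+n})=(\fp^-)^n\mathcal K_1$.
\end{proof}

\subsection{The contribution of one discriminant}

In the rest of this section $B$ is a division algebra and $k\geq4$. So $[H]$ is compact and $V_0$ is
anisotropic. For a smooth vector $f$ in a cuspidal representation and $d\in\bQ^\times$, put
\[ c_f(d,y)=\int_{[H]}\sum_{Q(\xi)=d}f_\xi(h\bt(y))\,dh,\qquad
Z_d(f)=\int_0^\infty c_f(d,y)\,y^{k-3}\frac{dy}y . \]

\begin{lemma}\label{lem:limit}
The expression for $Z_d(f)$ converges absolutely and is continuous in $f$. For every $d$ and $K$ there are
elements $\mathsf T_R$ of the group algebra $\bC[N(\bA_f)]$ such that
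\[ \lim_{R\to\infty}Z(\mathsf T_Rf)=Z_d(f) \]
for all $K$-invariant $f$.
\end{lemma}
\begin{proof}
Let $h$ lie in a compact set which covers $[H]$. Then $f_\xi(h\bt(y))$ vanishes unless $\xi$ is a non-zero
element of a fixed lattice in $V_0$. All derivatives of $f$ are bounded. So Parseval's formula on $[N]$
gives, for every $C>0$,
\begin{equation}\label{eq:pars}
\sum_\xi|f_\xi(h\bt(y))|^2\,(1+y\|\xi\|)^{C}\ll1 ,
\end{equation}
where the bound is the square of a continuous seminorm of $f$. By the Cauchy--Schwarz inequality, all sums
below decrease rapidly as $y\to\infty$, and for $y\leq1$ we have
\begin{equation}\label{eq:bounds}
\begin{gathered}
\sum_{\xi}|f_\xi(h\bt(y))|\log(2+\|\xi\|)\ll y^{-3/2-\varepsilon},\\
\sum_{Q(\xi)=d}|f_\xi(h\bt(y))|\ll y^{-1/2-\varepsilon}.
\end{gathered}
\end{equation}
For the second bound we used that the quadric $Q=d$ has $O(X^{1+\varepsilon})$ lattice points of size at
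most $X$. This follows by fixing one coordinate and counting representations by a definite binary form.
Since $k-3\geq1$, the first assertion follows.

Let $q$ be a large prime. Then $d\in\bZ_q$, the lattice $L_q$ is self-dual, and $\bn(L_q)\subset K$. Write
the characteristic function of $\{x\in L_q/qL_q\mid Q(x)\equiv d\}$ as
\[ \sum_{X\in q^{-1}L_q/L_q}\alpha_q(X)\,\psi_q((x,X)), \]
and put $f^{(q)}=\sum_X\alpha_q(X)\,\bn(X)f$. The set has at most $2q^2$ elements, so
$\sum|\alpha_q(X)|^2\leq2/q$ and $\sum|\alpha_q(X)|\leq\sqrt2\,q$. Hence $f^{(q)}\ll q$ uniformly. Moreover
\[ \int_{[H]}f^{(q)}(h\bt(y))\,dh=c_f(d,y)+\mathcal E_q(y),\qquad
\mathcal E_q(y)=\sum_{d'\equiv d\ (q),\ d'\neq d}c_f(d',y). \]
Let $\mathsf T_Rf$ be the average of $f^{(q)}$ over the primes $q\in[R,2R]$, and let $\mathcal E(y)$ be the
average of $\mathcal E_q(y)$. If $Q(\xi)\neq d$, then only $O(\log(2+\|\xi\|))$ primes divide $Q(\xi)-d$.
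So \eqref{eq:bounds} and the bound for $f^{(q)}$ give, for $y\leq1$,
\[ \mathcal E(y)\ll\frac{\log R}R\,y^{-3/2-\varepsilon}\qquad\text{and}\qquad
\mathcal E(y)\ll R+y^{-1/2-\varepsilon}. \]
For $y\geq1$ we have $\mathcal E(y)\ll y^{-C}R^{-1}\log R$. We use the first bound for
$R^{-4/3}\leq y\leq1$ and the second for $y<R^{-4/3}$. As $k-3\geq1$, we obtain
\[ \int_0^\infty|\mathcal E(y)|\,y^{k-3}\frac{dy}y\ll R^{-1/3+2\varepsilon}, \]
which tends to zero.
\end{proof}

\begin{lemma}\label{lem:Zd}
If $\cB_\xi$ is non-zero on a cuspidal representation, then so is $Z_{Q(\xi)}$.
\end{lemma}
\begin{proof}
By Witt's theorem, the vectors of norm $Q(\xi)$ form one $H(\bQ)$-orbit. Hence, for $X\in V_0(\bA)$,
\[ Z_{Q(\xi)}(\bn(X)f)=\int_0^\infty\!\!\int_{H_\xi(\bA)\backslash H(\bA)}
\psi\big((yh^{-1}\xi,X)\big)\,\cB_\xi(h\bt(y)f)\,y^{k-3}\,dh\,\frac{dy}y , \]
where $y$ scales the real component only. The map $(h,y)\mapsto yh^{-1}\xi$ is injective. If
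$\cB_\xi(f)\neq0$, the right side is therefore the Fourier transform of a non-zero finite measure on
$V_0(\bA)$. So it is not identically zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:inj}}

Put
\[ Z^i(v)=Z(A_i(w_i^\circ\otimes v)),\qquad Z_d^i(v)=Z_d(A_i(w_i^\circ\otimes v)),\qquad d_i=Q(\xi_i). \]
The form $Z_{d_i}$ is non-zero on $\pi^i_\infty\otimes\pi_\tau$ by Lemma \ref{lem:Zd}. It is continuous and
invariant under $\delta$, so it is non-zero on the $K_\infty$-finite vectors of $\cD_i\otimes\pi_\tau$. It
transforms under $\fh$ by a character. Thus Lemma \ref{lem:arch} gives $Z^i_{d_i}\neq0$. On the other hand
$Z^0_{d_1}=0$, because holomorphic cusp forms have Fourier coefficients only in the cone $Q(\xi)<0$.

Let $x=\sum_i\alpha_i(\omega_i-\delta\omega_i)$ satisfy $P\circ x=0$. By \eqref{eq:PZ} we have
$\alpha_0Z^0+\alpha_1Z^1=0$. Evaluating at $\mathsf T_Rv$ and using Lemma \ref{lem:limit}, we get
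$\alpha_0Z^0_d+\alpha_1Z^1_d=0$ for every $d$. Taking $d=d_1$ gives $\alpha_1=0$, and then taking $d=d_0$
gives $\alpha_0=0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The comparison of rational structures}\label{sec:compare}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove Theorem \ref{thm:main}. Take $a,b$ as in Proposition \ref{prop:twists}(2), and put
\[ V=V(a),\quad\pi=\pi^*\otimes\chi_a,\qquad V'=V_B(b),\quad\pi'=\pi^B\otimes\chi_b . \]
Objects attached to $V'$ carry a prime. By \eqref{eq:twist}, it is enough to compare $M=M(\pi)$ and
$M'=M(\pi')$.

\subsection{The transfer}

Let $\Theta$ be the $E$-vector space of $G(\bA_f)$-coinvariants of $\cS(V(\bA_f)^2,E)\otimes_E\pi_E$, and
define $\Theta'$ in the same way. By (T1), $\Theta_\tau$ and $\Theta'_\tau$ are irreducible representations of
$\Mp(\bA_f)$ for every $\tau$.

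\begin{lemma}\label{lem:iota}
There is an $E$-linear bijection $\iota:\Theta\to\Theta'$ such that every $\iota_\tau$ is
$\Mp(\bA_f)$-equivariant.
\end{lemma}
\begin{proof}
Let $\tau_0$ be the inclusion of $E$ in $\bC$. By (T1), the local components of $\Theta_{\tau_0}$ and
$\Theta'_{\tau_0}$ are $\sigma(\phi_p,\eta^{(a)})$ and $\sigma(\phi_p,\eta_p\eta^{(b)})$. These agree, so the
equivariant maps $\Theta_{\tau_0}\to\Theta'_{\tau_0}$ form a line.

The group $\Mp(\bQ_p)$ is generated by the canonical lifts of the $\bn(\beta)$ and of the opposite elements
$\bn^-(\beta)$. The first act by multiplication by $\psi(\tr\,\beta Q(x))$, and the second by the conjugates of
such operators under the Fourier transform. Let $\gamma\in\Aut(\bC)$ act on the values of Schwartz functions,
and let $u\in\bZ_p^\times$ satisfy $\gamma(\psi(x))=\psi(ux)$ on $\bQ_p$. These formulae show that conjugation
by $\gamma$ changes the operators $\bn(\beta)$ and $\bn^-(\beta)$ into $\bn(u\beta)$ and $\bn^-(u^{-1}\beta)$.
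The rule is the same for $V$ and for $V'$. So $\gamma$ carries equivariant maps
$\Theta_\tau\to\Theta'_\tau$ to equivariant maps $\Theta_{\gamma\tau}\to\Theta'_{\gamma\tau}$.

Normalize the map for $\tau_0$ so that one of its matrix entries, with respect to $E$-bases, is $1$. Then it is
fixed by $\Aut(\bC/E)$, so it is defined over $E$. Its conjugates are the maps $\iota_\tau$.
\end{proof}

Fix $\tau$. By Proposition \ref{prop:twists} and (T6), the central values of ${}^\tau\Pi\otimes\chi_a$ and
${}^\tau\Pi\otimes\chi_b$ are non-zero. By (T4), the theta lifts of $\pi^i_\infty\otimes\pi_\tau$ and
$\pi^i_\infty\otimes\pi'_\tau$ are non-zero. They are isomorphic by Lemma \ref{lem:iota}, so by (T3) they are
the same space $\sigma^i$.

The form $\theta(\varphi_\infty\otimes\varphi,A_i(w\otimes v))$ depends on $\varphi\otimes v$ only through its
image $u\in\Theta_\tau$. We denote it by $\theta_i(\varphi_\infty,w,u)$. By Howe duality at the real place and
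Schur's lemma, the maps $\theta_i$ and $\theta_i'\circ\iota_\tau$ are proportional. We scale $A_i'$ so that
\begin{equation}\label{eq:match}
\theta'_i(\varphi_\infty,w,\iota_\tau u)=\theta_i(\varphi_\infty,w,u)
\end{equation}
for all $\varphi_\infty,w,u$. We then define
\[ J_\tau:M_\tau\longrightarrow M'_\tau,\qquad J_\tau(\omega_i)=\omega_i',\quad
J_\tau(\delta\omega_i)=\delta\omega_i' . \]
This bijection preserves Hodge types and commutes with $\delta$. It remains to prove that the $J_\tau$ are the
scalar extensions of a single $E$-linear map.

\subsection{Rationality on $M^-$}

Put $\mathbf e=(e_+,e_-)\in V^2$ and $T_0=Q(\mathbf e)$. The matrix $T_0$ is the same for $V$ and for $V'$. The
closed subvariety $Q(x)=T_0$ of $V^2$ is $H\backslash G$, and by Witt's theorem its rational, local and adelic
points each form one orbit. For $x\in M$ put
\[ \cP(x,\varphi\otimes v)=\int_{H(\bA_f)\backslash G(\bA_f)}\varphi(g^{-1}\mathbf e)\,P(x(gv))\,dg . \]
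The integrand is locally constant with compact support. So $\cP$ is an $E$-bilinear map $M\times\Theta\to E$.
Every locally constant function with compact support on the orbit is the restriction of some $\varphi$. Hence
$\cP(x,\cdot)=0$ if and only if $P\circ x=0$, and the same holds after scalar extension.

\begin{lemma}\label{lem:period}
For $x\in M_\tau$ and $u\in\Theta_\tau$ we have $\cP'(J_\tau x,\iota_\tau u)=\cP(x,u)$.
\end{lemma}
\begin{proof}
Let $\widetilde\bt(y)$, $y>0$, be the one-parameter subgroup of $\Mp(\bR)$ which acts on Schwartz functions by
$\varphi(x_1,x_2)\mapsto\varphi(yx_1,y^{-1}x_2)$. It does not depend on $V$. For an adelic Schwartz function
$\Phi$, unfolding gives
\[ \theta(\Phi,f)_{T_0}(\widetilde\bt(y))
=\int_{H(\bA)\backslash G(\bA)}\Phi(g^{-1}\mathbf e)\int_{[H]}f(h\bt(y)g)\,dh\,dg . \]
If $\Phi$ has compact support, the outer integral is over a compact set, and we obtain
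\[ \int_0^\infty\theta(\Phi,f)_{T_0}(\widetilde\bt(y))\,y^{k-3}\frac{dy}y
=\int_{H(\bA)\backslash G(\bA)}\Phi(g^{-1}\mathbf e)\,Z(gf)\,dg . \]
The left side depends only on the form $\theta(\Phi,f)$. Apply this to both sides of \eqref{eq:match} with
$w=w_i^\circ$, and let the restriction of $\varphi_\infty$ to $H(\bR)\backslash G(\bR)$ tend to the Dirac measure
at $\mathbf e$. By \eqref{eq:PZ} we get the assertion for $x=\omega_i$. Both sides change sign under $\delta$, so
it also holds for $x=\delta\omega_i$.
\end{proof}

\begin{lemma}\label{lem:minus}
There is an $E$-linear bijection $J^-:M^-\to M'^-$ whose scalar extensions are the restrictions of the $J_\tau$.
\end{lemma}
\begin{proof}
The local components of $\pi_\tau$ are generic, since genericity is preserved by $\Aut(\bC)$. By (T1), the
finite components of $\sigma^i$ are $a$-generic. By Proposition \ref{prop:generic}, $\sigma^i$ is $d_i$-generic
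for some $d_i\in\bQ^\times$, and $d_1>0$ by Proposition \ref{prop:twists}(1). Now regard $\sigma^i$ as a lift from
$V'$. By (T5), $\pi'_\tau$ satisfies the hypothesis of Proposition \ref{prop:inj}. So $x\mapsto\cP'(x,\cdot)$ is
injective on $M'^-_\tau$, and hence on $M'^-$.

Choose $u_1,u_2\in\Theta$ such that $\cP'(\cdot,\iota u_1)$ and $\cP'(\cdot,\iota u_2)$ are coordinates on $M'^-$.
Define $J^-$ by $\cP'(J^-x,\iota u_l)=\cP(x,u_l)$ for $l=1,2$. By Lemma \ref{lem:period}, every $J_\tau$ satisfies
the same equations on $M^-_\tau$.
\end{proof}

\subsection{Rationality on $M^+$}

\begin{lemma}\label{lem:sim}
There is $c\in E^\times$ such that
$\langle J_\tau x_1,J_\tau x_2\rangle=\tau(c)\langle x_1,x_2\rangle$ for all $\tau$ and all $x_1,x_2\in M_\tau$.
\end{lemma}
\begin{proof}
By \eqref{eq:cup}, we must show that $\Omega_i'/\Omega_i=\tau(c)$ with $c$ independent of $i$ and $\tau$.

Consider first a local integral
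\[ \int_{G(\bQ_p)}(g\varphi_1,\varphi_2)\,(gv_1,v_2)\,dg \]
with data defined over $E$. The self-dual volume of $L^2$, for a lattice $L\subset V_{\bQ_p}$, is a power of $p$.
So the integrand takes values in $E$. The integral is the value at $s=0$ of a doubling zeta integral, obtained by
inserting $\Delta(g)^s$, where $\Delta$ is bounded, takes values in $p^\bZ$ and has compact level sets. This zeta
integral is a Laurent series in $p^{-s}$ with coefficients in $E$, and it is a rational function \cite{LR}. So it
lies in $E(p^{-s})$. Under every $\tau$ it converges absolutely at $s=0$, because $\pi_\tau$ is tempered. Hence the
values of the local integral under the various $\tau$ are the conjugates of one element of $E$. The same holds for
$G'$.

The lift $\overline\theta$ is obtained from $\theta$ by conjugation with the rational similitude
$\diag(1,1,-1,-1)$. So \eqref{eq:match} also holds for $\overline\theta$. Take $u_1,u_2\in\Theta$, represent $u_l$
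and $\iota u_l$ by finite sums of pure tensors over $E$, and take $S$ large for all of these. Apply (T4) to both
sides of \eqref{eq:match}, and use \eqref{eq:pet}. The real integrals on the two sides are identical, and they are
non-zero for suitable data because $\sigma^i\neq0$. After cancelling them we have
\[ L^S(\tfrac12,{}^\tau\Pi\otimes\chi_a)\ \tau(I)\ \Omega_i
=L^S(\tfrac12,{}^\tau\Pi\otimes\chi_b)\ \tau(I')\ \Omega_i' . \]
Here $I,I'\in E$ are the integrals over the finite places of $S$, and they do not depend on $i$ or $\tau$. Since
$\sigma^i\neq0$, we can choose $u_1,u_2$ with $I\neq0$, and then $I'\neq0$. By (T6), the number
\[ c=\frac{L^S(\frac12,\Pi\otimes\chi_a)}{L^S(\frac12,\Pi\otimes\chi_b)}\cdot\frac I{I'} \]
lies in $E$ and has the required property.
\end{proof}

Since $M'^+$ is dual to $M'^-$, there is a unique $E$-linear map $J^+:M^+\to M'^+$ with
\[ \langle J^+x_1,J^-x_2\rangle=c\,\langle x_1,x_2\rangle\qquad(x_1\in M^+,\ x_2\in M^-). \]
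By Lemmas \ref{lem:minus} and \ref{lem:sim}, the scalar extension of $J=J^+\oplus J^-$ by $\tau$ is $J_\tau$, for
every $\tau$. Thus $J\otimes_\bQ\bC=\bigoplus_\tau J_\tau$ preserves the Hodge decomposition, and $J$ is an
isomorphism of rational Hodge structures. This proves Theorem \ref{thm:main}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{sec:example}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The groups $\Gamma(1,D)$}

Let $p\mid D$, and let $K_p$ be the stabilizer of the non-principal lattice. The following local facts are well
known (cf. \cite{RW},\cite{DPRT}). An Iwahori subgroup has index $p^2+1$ in $K_p$ and index $p+1$ in the stabilizer
of the principal lattice \cite[subsection 4.1]{Kit}. So the Iwahori--Hecke algebra has parameters $p^2$ and $p$. Its
square-integrable modules are characters which send the first generator to $-1$, and these have no $K_p$-fixed
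vector. Thus the tempered representations with a $K_p$-fixed vector are the unitary unramified principal series, and
in each the fixed vectors form a line. Their parameters are
\[ \mu\oplus\mu^{-1}\oplus(\chi\otimes S_2),\qquad\mu,\chi\text{ unramified and unitary},\quad\chi^2=1 . \]
These are exactly the tempered symplectic parameters of dimension four and conductor $p$.

By subsection \ref{subsec:gt}, the eigenforms of general type for $\Gamma(1,D)$ therefore correspond bijectively to
the newforms of general type for $K(D)$. In Corollary \ref{cor:main} we have $N=D$ and $r=1$. Summing over the Galois
orbits of eigenforms gives \eqref{eq:intro}.

\subsection{The case $D=6$, $j=2$}

Kitayama's table \cite[section 6]{Kit} gives the following dimensions.
\begin{center}
\begin{tabular}{|c|cccccc|}\hline
$k$&5&6&7&8&9&10\\ \hline
$\dim S_{k,2}(\Gamma(1,6))$&0&1&2&2&4&5\\ \hline
\end{tabular}
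\end{center}
All eigenforms in these spaces are of general type. Indeed, the infinitesimal character $(k-\frac12,\frac32)$
excludes the non-tempered Arthur parameters. A parameter of Yoshida type would consist of elliptic newforms of
weights $2k$ and $4$ whose levels have product $6$. There is no cusp form of weight $4$ and level $1$, $2$ or $3$, so
the form of weight $2k$ would have level one. On its summand, the local characters of the component groups are trivial
at all primes, while the character of $\pi^0_\infty$ is non-trivial. This contradicts the multiplicity formula of
\cite{Ish}.

In particular $S_{6,2}(\Gamma(1,6))$ is spanned by one eigenform $F$ of general type, with rational eigenvalues. Its
Hodge structure has dimension four over $\bQ$ and is isomorphic to that of the newform $F^*\in S_{6,2}(K(6))$ with the
same eigenvalues. Hence, after $F$ is multiplied by one constant, the periods of $F$ over the $3$-cycles of
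$\Gamma(1,6)\backslash\fH_2$ and those of $F^*$ over the $3$-cycles of $K(6)\backslash\fH_2$, both with coefficients in
$\cV_{6,2}$, span the same $\bQ$-subspace of $\bC$.

\end{document}
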